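# Rounding multiflows: constant congestion for bounded treewidth, and O(log log n) for planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chekuri, Shepherd and Weibel asked whether fractional multiflows in graphs excluding a fixed minor can be made integral at the cost of a constant factor in congestion. We prove this for graphs of treewidth $k$, with factor $O(k^{10})$. This answers the question for every class that excludes a planar minor. For planar graphs we obtain the factor $O(\log\log n)$, an exponential improvement over randomized rounding. Both results hold for arbitrary demand pairs and for unsplittable flows.

## 1. Introduction

Let $G$ be an undirected graph with terminal pairs $(s_i,s_i')$ and demands $0<d_i\le d_{\max}$. A *fractional multiflow* distributes each $d_i$ over $s_i$–$s_i'$ paths. It is *unsplittable* if each pair uses a single path. The *load* of an edge is the total flow through it. How much must the loads grow when a fractional multiflow is made unsplittable? For unit demands and capacities, this is the integrality gap question for congestion minimization.

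### Previous results

Randomized rounding gives the factor $O(\log n/\log\log n)$ in all $n$-vertex graphs [RT]. In general graphs the gap is at least $\Omega(\log\log n/\log\log\log n)$ [A+].

Chekuri, Shepherd and Weibel [CSW] raised the question of a constant bound for planar and minor-free graphs. They also conjectured that the integer flow-cut gap is within a constant factor of the fractional one. They noted that this was unknown even if the constant may depend on the graph class.

For arbitrary demand pairs, constant bounds are known in these cases:

- **Series-parallel graphs (treewidth 2).** The integer flow-cut gap is at most 5 [CSW]. Fractional loads $x(e)$ can be made unsplittable with loads at most $2x(e)+7.2\,d_{\max}$ [AKPS].
- **Outerplanar graphs.** An additive error of $2d_{\max}$ suffices [AK, AS].
- **$k$-outerplanar graphs.** The integer flow-cut gap is $2^{O(k)}$ [CSW].

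Other results restrict the demand graph [AKPS, PS], or route only a fraction of the pairs [EMPR]. To my knowledge, nothing better than $O(\log n/\log\log n)$ was known for planar graphs, or even for treewidth 3.

### New results

**Theorem 1.** Let $G$ have treewidth $k\ge1$. For every fractional multiflow with loads $x(e)$, there is an unsplittable multiflow for the same demands with loads at most $O(k^{10})\,(x(e)+d_{\max})$.

**Theorem 2.** If $G$ is a simple planar graph on $n\ge 4$ vertices, the same holds with loads at most $O(\log\log n)\,(x(e)+d_{\max})$.

So for unit demands and capacities, the optimal congestion is within these factors of $\max(1,\mathrm{LP})$, where LP is the optimal fractional congestion. In particular, the class-dependent conjecture of [CSW] holds for bounded treewidth.

Combining the theorems with known fractional flow-cut gaps gives these integer flow-cut gaps:

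| Class | Fractional gap from | Previous integer gap | New integer gap |
|---|---|---|---|
| $k$-outerplanar | [C+] | $2^{O(k)}$ | $k^{O(1)}$ |
| pathwidth $k$ | [AFGN] | $O_k(\log n/\log\log n)$ | $k^{O(1)}$ |
| planar | [R] | $O(\log n/\log\log n)$ | $O(\sqrt{\log n}\,\log\log n)$ |

A constant bound for all planar graphs remains open.

### Method

Our treewidth proof resembles the approach of Ganian and Ordyniak [GO] for Edge Disjoint Paths. They describe how a solution crosses each cut of a decomposition by a small *record*. They then *simplify* the part behind the cut to a small representative. Their exact algorithm needs small edge cuts, because unboundedly many paths can cross a small vertex separator.

For rounding, a similar idea works with vertex separators. A single crossing has few possible records, and it is enough to preserve approximately how many crossings have each record. We simplify each subtree to a few virtual edges, and send the bounded errors along reserve paths. Such reserve paths come from work of Bojańczyk and Pilipczuk [BP], in a form used by Geniet and Giocanti [GG] for cycle bases.

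The planar proof is independent. It works in the dual graph, where small edge cuts are short cycles, and builds a simplified representative of the flow at each scale of cut size. Randomized rounding handles all scales above $\log n$. Each of the remaining $O(\log\log n)$ scales costs an additive constant.

## 2. Preliminaries

Graphs may have parallel edges. A *commodity* is a random walk with finite support and two fixed ends. Here "random walk" means any probability distribution on walks. A *system* is a finite list of commodities. Its *load* on an edge is the expected total number of traversals of that edge.

A *realization* of a system chooses, for each commodity, one walk with the same ends. This walk need not be in the support. Walks can be shortened to paths at the end.

For $Z\subseteq V(G)$, let $\gamma(G,Z)$ be the least $\gamma$ with the following property: every system with all ends in $Z$ and load $x$ has a realization with load at most $\gamma\,(x+1)$ on every edge. Put $\gamma(G)=\gamma(G,V(G))$. This is the maximum of $\gamma$ over the components of $G$.

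**It suffices to bound $\gamma(G)$.** Write $D=d_{\max}$, and group the demands into classes $d_i\in(2^{-j-1}D,\,2^{-j}D]$ for $j\ge0$. Normalizing each flow in class $j$ to value 1 gives a system with load $x_j$, where $\sum_j2^{-j-1}Dx_j\le x$. Realizing the classes separately gives an unsplittable multiflow with load at most
$$\sum_j 2^{-j}D\,\gamma(G)(x_j+1)\le 2\gamma(G)(x+D).$$

We use two standard facts.

**Lemma 3.**

(a) Suppose some random walks have fixed starting vertices, always end in a set $Z$, and have total load $x$. Then there are walks from the same starting vertices to $Z$ with total load at most $\lceil x\rceil$.

(b) If every commodity of a system with load $x$ has an end in a set $A$, then the system has a realization with load at most $x+|A|$. In particular, $\gamma(G,A)\le|A|$.

*Proof.* For (a), contract $Z$ to a sink and use the integrality of single-commodity flows with capacities $\lceil x\rceil$. For (b), group the commodities by an end in $A$ and apply (a) to each group. ∎

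**Lemma 4** (Karp et al. [K+], following Beck and Fiala [BF]). Let $Y_1,\dots,Y_m$ be finitely supported random vectors with nonnegative entries, each always of $\ell_1$-norm at most $\Delta$. There are $y_i$ in the support of $Y_i$ such that $\sum_i y_i\le\sum_i\mathbb E Y_i+\Delta$ in every coordinate.

*Proof.* Give each possible value $o$ of each $Y_i$ a variable $p_o$, initially its probability. Keep the variables of each $Y_i$ summing to 1, and freeze a variable when it reaches 0 or 1.

Keep $\sum_o p_o\,o(j)$ fixed for coordinate $j$ as long as $\sum_{o\text{ unfrozen}}(1-p_o)\,o(j)>\Delta$. Once this fails, release coordinate $j$ for good. It can then grow by at most $\Delta$.

Suppose $f>0$ variables are unfrozen, and they belong to $m'$ of the vectors. Then $\sum_{o\text{ unfrozen}}(1-p_o)=f-m'>0$, so fewer than $f-m'$ coordinates are still kept fixed. There are therefore fewer equations than unfrozen variables, and we can move until another variable freezes. ∎

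## 3. Rounding along a tree-decomposition

Consider a rooted tree-decomposition of $G$ with bags $V_t$. The *adhesion* $A_t$ is the intersection of $V_t$ with the bag of its parent, and is empty at the root.

We call this an *$(a,b)$-decomposition* if:

- $|A_t|\le a$ for every $t$;
- for every $t$ and every pair of distinct $u,v\in A_t$, we are given a $u$–$v$ *reserve path* $R_t^{uv}$ in $G$;
- each edge lies on at most $b$ reserve paths, counted with multiplicity.

Assign each edge to one node whose bag contains both its ends. Let $G_t$ consist of the vertices in the bags of the subtree rooted at $t$, and the edges assigned to that subtree. We will use the following property.

> **(S)** A vertex of $G_t$ outside $A_t$ lies in no bag outside the subtree of $t$. Hence all its edges belong to $G_t$.

The *simplified graph* $H_t$ has vertex set $V_t$. It contains the edges assigned to $t$. It also contains one *virtual edge* $(c,uv)$ for each child $c$ of $t$ and each pair of distinct $u,v\in A_c$.

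**Proposition 5.** Let $a,g\ge1$. Suppose $G$ has an $(a,b)$-decomposition, the set $Z$ contains every adhesion, and $\gamma(H_t,Z\cap V_t)\le g$ for all $t$. Then
$$\gamma(G,Z)=O\big(g(a^3+b)+a^2b\big).$$

*Proof.* Fix a system with ends in $Z$ and load $x$. For each end $s$ of each commodity, attach a private leaf with bag $\{s\}$ to a node whose bag contains $s$. This preserves the hypotheses.

Call a commodity *local at $t$* if its ends lie in $Z\cap V_t$ and its walk always lies in $G_t$. Steps 1 and 2 reduce the problem to local commodities. Step 3 realizes those.

**Step 1: split each commodity into two climbs and a local commodity.**

Let $W$ be a commodity from $s$ to $s'$, with private leaves $\lambda$ and $\lambda'$. Among the common ancestors of these leaves, let $\tau$ be the lowest with $\Pr[W\subseteq G_\tau]\ge1/2$. The root qualifies, so $\tau$ exists. Let $c$ be the child of $\tau$ whose subtree contains $\lambda$.

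The walk $W$ meets $A_c$ with probability at least $1/2$. Indeed, if $W$ misses $A_c$, then (S) shows that $W\subseteq G_c$ and that $\lambda'$ is in the subtree of $c$. So either this never happens, or $c$ is a common ancestor below $\tau$, in which case it has probability less than $1/2$.

Hence some $u\in A_c$ is the first vertex of $W$ in $A_c$ with probability at least $1/(2a)$. Condition on this event, and let $P$ be the segment of $W$ up to its first visit to $u$. We call $P$ a *climb*. Its load is at most $2a$ times that of $W$. Define a climb $P'$ from $s'$ to a vertex $u'$ in the same way, using the reverse of $W$.

Form a $u$–$u'$ commodity by following $P$ backwards, then $W$ conditioned on $W\subseteq G_\tau$, and then $P'$. This commodity is local at $\tau$. Realizing it and the two climbs realizes $W$. All the new commodities together have load at most $(8a+2)x\le10ax$.

**Step 2: round the records of the climbs.**

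Consider a climb. Let $\lambda=c_0,c_1,\dots,c_m=c$ be its path in the tree, and let $X_j$ be its first vertex in $A_{c_j}$. By (S), the walk cannot meet $V_{c_{j+1}}$ before it meets $A_{c_j}$. So these first visits exist and occur in order.

For $0\le j<m$, the subwalk from $X_j$ to $X_{j+1}$ is a *step at $c_j$*. It may have no edges. It lies in $G_{c_{j+1}}$, and both its ends are in $Z\cap V_{c_{j+1}}$. Its *record* is the random triple $(c_j,X_j,X_{j+1})$.

Let $\mu(\rho)$ be the expected number of steps with record $\rho$, over all climbs. A step with record $\rho$ has *cost* $1/\mu(\rho)$. The *weight* of a step is its expected cost. At most $a^2$ records begin with a given node, and each record with $\mu(\rho)>0$ contributes exactly 1 to the total weight. Therefore
$$\text{the steps at any one node have total weight at most }a^2. \tag{1}$$

*Cutting the climbs.* For each climb, lay out its steps as consecutive intervals of the real line, starting at 0, with lengths equal to their weights. For each interval $[h,h+1]$, $h\in\mathbb Z$, that they cover, consider the step containing a uniformly random point of it.

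Apply Lemma 4, with $\Delta=1$, to the unit vectors indicating the nodes of these random steps. By (1), we can *mark* one step overlapping each such unit interval in positive length, with at most $a^2+1$ marked steps at each node.

Cut each climb into *pieces* just before its marked steps. The first step of a piece has weight at most $a^2$. Its other steps are unmarked, so they cover no interval $[h,h+1]$ and have total weight less than 2. Thus each piece has expected cost at most $a^2+2$.

*Choosing records.* Put $\Delta=2a^2+4$. Treat the pieces as separate random objects, and condition each on having cost at most $\Delta$. By Markov's inequality, this event has probability at least $1/2$.

Associate with a piece the vector $\sum_\rho \mathbf e_\rho/\mu(\rho)$, summed over the records of its steps. This vector has $\ell_1$-norm at most $\Delta$. The conditional expectations of these vectors sum to at most 2 in each coordinate. Lemma 4 therefore selects an outcome of each piece so that
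$$\text{each record }\rho\text{ occurs at most }(\Delta+2)\mu(\rho)\text{ times.} \tag{2}$$

Now discard the selected walks and keep only their records. Replace each selected step with record $\rho=(c,u,v)$ by a new $u$–$v$ commodity, which takes the value $Q$ with probability
$$\frac{\mathbb E[\text{number of original steps that have record }\rho\text{ and equal }Q]}{\mu(\rho)}.$$
This commodity is local at the parent of $c$. By (2), the new commodities have load at most $\Delta+2$ times the load of the climbs.

Within a piece, consecutive new commodities share an end. The first piece starts, and the last piece ends, at the fixed ends of the climb. At a cut before a marked step at $c$, one piece ends in $A_c$ and the next starts in $A_c$. If these two vertices differ, join them by their reserve path. These joins have total load at most $(a^2+1)b$.

It remains to realize a system of local commodities with load
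$$x'\le10a(\Delta+2)\,x\le80a^3x.$$

**Step 3: realize the local commodities, from the root down.**

Assign each commodity to one node at which it is local. Let $x_t$ be the load of those assigned to $t$, so that $\sum_tx_t=x'$.

We construct for each node $t$ a system $I_t$ of *inherited* commodities. They lie in $G_t$, have their ends in $A_t$, and satisfy
$$\operatorname{load}(I_t)\le g\sum_{t'\text{ a proper ancestor of }t}x_{t'}. \tag{3}$$
At the root, $I_t$ is empty.

To process $t$, give multiplicity $g$ to each commodity assigned to $t$, and multiplicity 1 to each commodity of $I_t$. By (3), their load counted with multiplicity is at most $g\sum_{t'}x_{t'}$, where $t'$ ranges over $t$ and its ancestors.

Split each walk into edges assigned to $t$ and maximal subwalks whose edges lie in a single $G_c$, for a child $c$. By (S), such a subwalk has both its ends $u,v$ in $A_c$. Delete it if $u=v$, and otherwise replace it by the virtual edge $(c,uv)$. This gives commodities in $H_t$ with unchanged ends. Let $w$ be their load counted with multiplicity.

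In $H_t$, realize the commodities assigned to $t$ using $\gamma(H_t,Z\cap V_t)\le g$. Realize the inherited ones using Lemma 3(b) with $A=A_t$. Each edge $e$ of $H_t$ is then traversed
$$N(e)\le w(e)+g+a$$
times. If $e$ is an edge of $G$, this is at most $gx'(e)+g+a$.

If $e=(c,uv)$ is virtual, pass $\min(N(e),\lfloor w(e)\rfloor)$ of its traversals to $I_c$ as $u$–$v$ commodities. Give each the average distribution, counted with multiplicity, of the subwalks that $e$ replaced. Those subwalks have total mass $w(e)$, and we create at most $w(e)$ commodities. So no edge load increases, and (3) holds for $c$. Send the remaining traversals of $e$ along $R_c^{uv}$. There are at most $g+a+1$ of them.

After all nodes are processed, work from the leaves up, substituting the realization of each inherited commodity for the traversal it represents. This realizes every local commodity in $G$.

Each edge of $G$ is assigned to exactly one node. Including the joins from Step 2, the total load is at most
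$$80ga^3x+g+a+b(g+a+1)+b(a^2+1).$$
This proves the proposition. ∎

The factor $g$ is paid only at the node to which a commodity is assigned. Inherited commodities incur only additive errors, so the depth of the tree does not enter the bound.

## 4. Proof of Theorem 1

We first treat pathwidth, where we construct the reserve paths directly.

**Proposition 6.** If $G$ has a path-decomposition with bags of size at most $a$, then $\gamma(G)=O(a^6)$.

*Proof.* Let $\Gamma_a$ be the supremum of $\gamma$ over these graphs. Then $\Gamma_1=0$. Let $a\ge2$, and let $G$ be connected, with nonempty bags $B_1,\dots,B_m$.

Assign each edge to one bag containing both its ends. For an interval $I$ of indices, let $G[I]$ consist of the vertices of these bags and the edges assigned to them. Call $I$ *good* if some bag $B_t$ with $t\in I$ lies within one component of $G[I]$. We call $t$ a *witness*.

Repeatedly remove the shortest good initial interval of the remaining indices. This gives consecutive good intervals $I_1,\dots,I_p$, and a final interval that is empty or not good. Since $G$ is connected, $p\ge1$. Let $t_j$ be a witness for $I_j$, and let $r_j$ be the last index of $I_j$. Put
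$$Z=\bigcup_{j=1}^p(B_{t_j}\cup B_{r_j}).$$

*Claim 1: $\gamma(G-Z)\le\Gamma_{a-1}$.*

Let $C$ be a component of $G-Z$. The indices of the bags meeting $C$ form an interval that contains no $r_j$. It lies in an interval $J$ which is either some $I_j\setminus\{r_j\}$ or the final interval. In both cases $J$ is not good.

All edges of $C$ are assigned within $J$, so $C$ lies in one component of $G[J]$. Hence $C$ contains no entire bag. The sets $B_t\cap V(C)$ therefore form a path-decomposition of $C$ with bags of size at most $a-1$.

*Claim 2: $\gamma(G,Z)=O(a^4)$.*

Put $t_0=1$ and $t_{p+1}=m$. For $0\le j\le p$, let $V_j=\bigcup_{t_j\le t\le t_{j+1}}B_t$. This is a path-decomposition whose adhesions are $B_{t_1},\dots,B_{t_p}$.

Choose the reserve paths for $B_{t_j}$ inside $G[I_j]$. These subgraphs are edge-disjoint, so we obtain an $(a,a^2)$-decomposition.

A vertex of $Z\cap V_j$ lies in $B_{t_j}$, in $B_{t_{j+1}}$, or (when $j\ge1$) in $B_{r_j}$. So $|Z\cap V_j|\le3a$. By Lemma 3(b), Proposition 5 applies with $g=3a$, and the claim follows.

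Now take any system with load $x$, and divide its commodities into two groups.

First take those that meet $Z$ with probability less than $1/a$, and condition them on avoiding $Z$. By Claim 1, they can be realized with load at most $\frac a{a-1}\Gamma_{a-1}(x+1)$.

Condition each remaining commodity on meeting $Z$. These then have load at most $ax$. Apply Lemma 3(a) to their initial and reversed final segments. This gives walks from all their ends to $Z$, with total load at most $ax+1$.

Extend each of these commodities along its two new walks. The result is a system with ends in $Z$ and load at most $2ax+1$. Realize it by Claim 2, and follow the new walks back to the original ends. This costs $O(a^5)(x+1)$. (Moving terminals in this way is the rerouting device used in [CSW].)

Thus $\Gamma_a\le\frac a{a-1}\Gamma_{a-1}+O(a^5)$. Dividing by $a$ and summing gives $\Gamma_a/a=O(a^5)$. ∎

The *torso* of a node $t$ is obtained from $G[V_t]$ by turning the adhesions of $t$ and of its children into cliques. We use the following known result.

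**Theorem 7** ([GG, Lemma 5.1], derived from [BP, Lemma 5.9]). Every connected graph of treewidth $k$ has a tree-decomposition with these properties:

- every torso has pathwidth at most $3k+1$;
- for every node $t$ and pair $u,v\in A_t$, one can choose a $u$–$v$ path in $G$ so that each edge lies on $O(k^4)$ of the chosen paths, counted with multiplicity.

*Proof of Theorem 1.* We may assume $G$ is connected. Apply Theorem 7 to its underlying simple graph. Adhesions are cliques in torsos, so they have size at most $3k+2$. We therefore have a $(3k+2,\,O(k^4))$-decomposition.

Up to parallel edges, each $H_t$ is a subgraph of a torso. So $\gamma(H_t)=O(k^6)$ by Proposition 6. Proposition 5 with $Z=V(G)$ gives $\gamma(G)=O(k^{10})$. ∎

## 5. A lifting theorem

Let $\|\cdot\|$ be the $\ell_1$-norm on $\mathbb R^q$, and let $\mathbb T=\mathbb R^q/\mathbb Z^q$. For $\alpha\in\mathbb T$, let $|\alpha|$ be the least norm of a representative. A *lift* of a map $\psi$ into $\mathbb T$ is a map into $\mathbb R^q$ that equals $\psi$ modulo $\mathbb Z^q$.

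Call a finite metric space $(X,d)$ *$c$-coverable* if, for every $s>0$, it is covered by three families of sets such that:

- every set has diameter at most $cs$;
- distinct sets in the same family are at distance greater than $s$.

**Theorem 8.** Let $X$ be a $c$-coverable space with at most $N$ points, where $N\ge4$, in which distinct points are at distance at least 1. Suppose $\varphi:X\to\mathbb T$ satisfies $|\varphi(u)-\varphi(v)|\le d(u,v)$ for all $u,v$. Then $\varphi$ has an $O(\log\log N)$-Lipschitz lift. The implied constant depends only on $c$, and not on $q$.

Fix such $X$ and $\varphi$. A function $h$ from a subset of $X$ to $\mathbb R^q$ is *$(C,r)$-tame* if
$$\|h(u)\|\le Cr\qquad\text{and}\qquad\|h(u)-h(v)\|\le C\,d(u,v).$$
We say *$r$-tame* when $C$ is bounded in terms of $c$ alone. Each construction below changes $C$ only a bounded number of times, so all bounds are uniform in $r$, $q$ and $X$.

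### 5.1 Patching two lifts

A convex combination of two lifts is usually not a lift. We move from one lift to the other one integer unit at a time instead.

**Lemma 9.** Let $Y\subseteq X$, let $t:Y\to[0,1]$ be $(1/r)$-Lipschitz, and let $\psi:Y\to\mathbb T$. Suppose $\psi$ has $(C,r)$-tame lifts $h_0$ on $\{t<1\}$ and $h_1$ on $\{t>0\}$. Then $\psi$ has a $(9C+1,\,r)$-tame lift on $Y$.

*Proof.* Write $m\in\mathbb Z^q$ as a word of $\|m\|$ signed unit vectors: first $|m_1|$ copies of $\operatorname{sign}(m_1)\mathbf e_1$, then $|m_2|$ copies of $\operatorname{sign}(m_2)\mathbf e_2$, and so on. Let $m[j]$ be the sum of the first $j$ letters, or of all letters if $j>\|m\|$.

Changing one coordinate of $m$ by 1 inserts or deletes one letter. Hence $\|m[j]-m'[j]\|\le2\|m-m'\|$. For $\sigma\in[0,1]$, put $P(m,\sigma)=m\big[\lfloor \sigma\|m\|\rfloor\big]$. The indices $\lfloor \sigma\|m\|\rfloor$ and $\lfloor \sigma'\|m'\|\rfloor$ differ by at most $|\sigma-\sigma'|\,\|m\|+\|m-m'\|+1$. Therefore
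$$\|P(m,\sigma)-P(m',\sigma')\|\le3\|m-m'\|+|\sigma-\sigma'|\,\|m\|+1. \tag{4}$$

On $\{0<t<1\}$, the function $m=h_1-h_0$ is integer-valued and $(2C,r)$-tame. Define
$$h=\begin{cases}h_0&\text{where }t=0,\\ h_0+P(m,t)&\text{where }0<t<1,\\ h_1&\text{where }t=1.\end{cases}$$
This is a lift of $\psi$, and $\|h\|\le3Cr$.

Take distinct $u,v\in Y$ and put $\delta=d(u,v)\ge1$. Up to symmetry, there are four cases.

- **Both values of $t$ lie in $(0,1)$.** By (4), $\|h(u)-h(v)\|\le C\delta+6C\delta+2C\delta+1$.
- **$t(v)=0$ and $t(u)<1$.** Then $\|h(u)-h_0(u)\|\le2Cr\,t(u)\le2C\delta$, so $\|h(u)-h(v)\|\le3C\delta$.
- **$t(v)=1$ and $t(u)>0$.** Then $\|h(u)-h_1(u)\|\le2Cr(1-t(u))+1$, so $\|h(u)-h(v)\|\le3C\delta+1$.
- **$t(u)=0$ and $t(v)=1$.** Then $\delta\ge r$, so $\|h(u)-h(v)\|\le2C\delta$.

Each bound is at most $(9C+1)\delta$. ∎

### 5.2 Gluing and simplifying at one scale

Put $K=3c+1$, and write $B(o,R)$ for the closed ball of radius $R$ around $o$. For a scale $r>0$, take covering families $\mathcal U_1,\mathcal U_2,\mathcal U_3$ for $s=3r$.

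For each set $U$ in these families, fix a point $o_U\in U$ and put $U^+=\{u:d(u,U)<r\}$. Then $U^+\subseteq B(o_U,Kr)$. Within one family, distinct sets $U^+$ are at distance greater than $r$. This gives the following property.

> **(U)** Given $(C,r)$-tame functions on subsets of the sets $U^+$ of one family, their union is $(2C,r)$-tame.

Define
$$t_U(u)=\max\{0,\,1-d(u,U)/r\},\qquad t_i=\max_{U\in\mathcal U_i}t_U,$$
with $t_i=0$ for an empty family. The function $t_i$ is $(1/r)$-Lipschitz. It equals 1 exactly on the sets $U\in\mathcal U_i$, and is positive exactly on their enlargements $U^+$.

Let $X_i$ be the union of the sets in the first $i$ families. Then $X_0=\emptyset$, $X_3=X$, and
$$X_i\cap\{t_i<1\}\subseteq X_{i-1}. \tag{5}$$

**Lemma 10.** If $\psi:X\to\mathbb T$ has an $r$-tame lift on every ball of radius $Kr$, then it has an $r$-tame lift on $X$.

*Proof.* By (U), $\psi$ has an $r$-tame lift on $\{t_i>0\}$. Given an $r$-tame lift on $X_{i-1}$, Lemma 9 and (5) give one on $X_i$. Apply this for $i=1,2,3$. ∎

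Next we define the simplified representative of $\varphi$ at scale $r$. For $A\subseteq X$, a map $\psi:A\to\mathbb T$ is an *$r$-model* if, for every $o\in X$, the map $\psi-\varphi(o)$ has an $r$-tame lift on $A\cap B(o,Kr)$.

**Lemma 11.** For every $r>0$, there is an $r$-model defined on all of $X$.

*Proof.* The empty map is an $r$-model on $X_0$. Given an $r$-model $\psi$ on $X_{i-1}$, we construct one on $X_i$. Write $t=t_i$.

For each $U\in\mathcal U_i$, take an $r$-tame lift of $\psi-\varphi(o_U)$ on $X_{i-1}\cap U^+$. By (U), these form one $r$-tame function $w$. By (5), $w$ is defined at all points of $X_i$ with $0<t<1$. Put

- $p_0=t\,w$ on $X_i\cap\{t<1\}$, read as 0 where $t=0$;
- $p_1=(1-t)\,w$ on $X_i\cap\{t>0\}$, read as 0 where $t=1$.

Both functions are $r$-tame. Their norms are $O(r)$. For two points with $0<t<1$, the Lipschitz bound follows from the product rule. If $t(v)=0$, then $\|p_0(u)\|\le t(u)\cdot O(r)=O(d(u,v))$. The same argument applies to $p_1$ when $t(v)=1$.

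Define $\psi':X_i\to\mathbb T$ by
$$\psi'=\psi-p_0\ \text{ on }\{t<1\},\qquad \psi'=\varphi(o_U)+p_1\ \text{ on }U^+\quad(U\in\mathcal U_i).$$
The two formulas agree on the overlap, because there $p_0+p_1=w$ is a lift of $\psi-\varphi(o_U)$.

Fix $o\in X$ and put $Y=X_i\cap B(o,Kr)$. We find two partial lifts of $\psi'-\varphi(o)$.

On $Y\cap\{t<1\}$, take an $r$-tame lift of $\psi-\varphi(o)$ and subtract $p_0$.

If $U^+$ meets $Y$, then $d(o_U,o)\le2Kr$. So $\varphi(o_U)-\varphi(o)$ has a representative $\beta_U$ of norm at most $2Kr$. On $Y\cap U^+$, take the lift $\beta_U+p_1$. By (U), these form an $r$-tame lift on $Y\cap\{t>0\}$.

Lemma 9 now gives an $r$-tame lift on $Y$. So $\psi'$ is an $r$-model. Three rounds complete the proof. ∎

### 5.3 Proof of Theorem 8

Let $L$ be the least power of two with $L\ge2\log_2N+1$. We choose an $r$-model $\varphi_r$ on $X$ for each $r=1,2,4,\dots,L$.

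**The bottom scale.** Take $\varphi_1=\varphi$. On $B(o,K)$, the shortest representatives of $\varphi-\varphi(o)$ have norm at most $K$. They form a $2K$-Lipschitz lift, because distinct points are at distance at least 1. So $\varphi$ is a 1-model.

**The top scale.** Choose $\theta\in[0,1)^q$ uniformly at random. Let $\eta(u)$ be the representative of $\varphi(u)$ in $\theta+[0,1)^q$.

Fix $u,v$, and let $\xi$ be a shortest representative of $\varphi(v)-\varphi(u)$. The coordinates of $\eta(v)-\eta(u)-\xi$ are independent and lie in $\{-1,0,1\}$. The $j$-th is nonzero with probability $|\xi_j|$. The norm $S$ of this vector therefore satisfies $\mathbb E\,2^S\le e^{\|\xi\|}\le e^{d(u,v)}$. By Markov's inequality,
$$\Pr[S\ge2d(u,v)+L]\le2^{-L}.$$
By a union bound, we can fix $\theta$ so that
$$\|\eta(u)-\eta(v)\|\le3d(u,v)+L\qquad\text{for all }u,v. \tag{6}$$

We smooth $\eta$ by a partition of unity, as is standard in Lipschitz extension [LS]. Using the covers at scale $L$, put
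$$\lambda_U=\frac{t_U}{\sum_Vt_V},\qquad F(u)=\sum_U\lambda_U(u)\,\eta(o_U),$$
where the sums run over all three families.

At each point, at most three of the $t_U$ are nonzero, and their sum is at least 1. Hence $\sum_U|\lambda_U(u)-\lambda_U(v)|=O(d(u,v)/L)$. By (6), we also have $\|F(u)-\eta(u)\|=O(L)$.

It follows that $F$ is $O(1)$-Lipschitz. For $d(u,v)\ge L$, use the last bound and (6). For $d(u,v)<L$, write
$$F(u)-F(v)=\sum_U\big(\lambda_U(u)-\lambda_U(v)\big)\big(\eta(o_U)-\eta(u)\big),$$
and note that each vector with a nonzero coefficient has norm $O(L)$.

Take $\varphi_L=F\bmod\mathbb Z^q$. On $B(o,KL)$, the function $F-\eta(o)$ is an $L$-tame lift of $\varphi_L-\varphi(o)$. So $\varphi_L$ is an $L$-model, and it has the global $O(1)$-Lipschitz lift $F$.

**The scales in between.** For the other values of $r$, take $\varphi_r$ from Lemma 11. Each is built directly from $\varphi$, so constants do not accumulate between scales.

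For $r<L$ and every $o\in X$, the map
$$\varphi_r-\varphi_{2r}=\big(\varphi_r-\varphi(o)\big)-\big(\varphi_{2r}-\varphi(o)\big)$$
has an $r$-tame lift on $B(o,Kr)$. By Lemma 10, it has an $O(1)$-Lipschitz lift $h_r$ on all of $X$.

The sum $F+h_1+h_2+h_4+\dots+h_{L/2}$ is then a lift of $\varphi_1=\varphi$. Its Lipschitz constant is $O(\log L)=O(\log\log N)$. ∎

## 6. Proof of Theorem 2

We use the fact that planar graphs have Assouad–Nagata dimension at most 2.

**Theorem 12** ([B+, JL]; for the weighted form see also [L, Theorem 1.3]). There is an absolute constant $c$ such that the shortest-path metric of every finite connected planar graph with positive edge lengths is $c$-coverable.

Let $G$ be a connected simple plane graph. Take a system of $q$ commodities with load $x$, and orient the edges arbitrarily.

Let $f(e)\in\mathbb R^q$ list, for each commodity, the expected signed number of traversals of $e$. Then $\|f(e)\|\le x(e)$. Choose any one path for each commodity, and let $z(e)\in\mathbb Z^q$ be the corresponding signed indicator vector.

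For a function $\pi$ on the faces, put
$$\partial\pi(e)=\pi(\text{face left of }e)-\pi(\text{face right of }e).$$
The circulations of a connected plane graph are exactly the functions $\partial\pi$. (This use of face potentials for planar flows goes back to Hassin [H].) Each coordinate of $f-z$ is a circulation, so $f-z=\partial\pi$ for some $\mathbb R^q$-valued $\pi$.

Let $X$ be the set of faces, with the shortest-path metric of the dual graph, where the edge dual to $e$ has length $x(e)+1$. This space has at most $2n$ points, and distinct points are at distance at least 1. It is $c$-coverable by Theorem 12.

Put $\varphi=\pi\bmod\mathbb Z^q$. Since $z(e)$ is integral, the difference of $\varphi$ across $e$ is represented by $f(e)$, which has norm at most $x(e)$. By the triangle inequality, $|\varphi(u)-\varphi(v)|\le d(u,v)$ for all faces $u,v$.

Theorem 8 gives a $\Lambda$-Lipschitz lift $h$ of $\varphi$, with $\Lambda=O(\log\log n)$. Define
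$$f^*=f-\partial h=z+\partial(\pi-h).$$

The function $\pi-h$ is integer-valued. So the second expression shows that each coordinate of $f^*$ is an integral flow of value 1 between the ends of its commodity. Choose a path between those ends in the support of that coordinate.

By the first expression, the number of chosen paths through $e$ is at most
$$\|f^*(e)\|\le x(e)+\Lambda\,(x(e)+1).$$
Hence $\gamma(G)=O(\log\log n)$, and the reduction in Section 2 gives Theorem 2. ∎
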